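# Harmonic spinors and dispersion: sharp global Strichartz estimates for the Dirac equation on nontrapping asymptotically flat manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which global Strichartz estimates hold for the massive and massless Dirac equations on a nontrapping asymptotically Euclidean manifold of dimension $n\ge2$. The metric may be large and long range, and no symmetry or spectral assumption is made. The only obstruction is a harmonic spinor decaying exactly like $|x|^{1-n}$. If there is none, the Euclidean estimates hold, including the $L^2_t$ endpoint. If there is one, we find the exact range of exponents that survives. Nonnegative scalar curvature rules out the obstruction, but nontrapping does not, even for metrics on $\mathbb R^3$ that are flat outside a ball. We also prove local smoothing, and small-data scattering for the cubic Dirac equation.

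## 1. Introduction

### Previous results

For scalar waves on asymptotically flat manifolds, global Strichartz estimates hold when no geodesic is trapped [MT, SW, ZZ]. For the Dirac equation on such manifolds, the global results I know require smallness or symmetry.

- Cacciafesta and de Suzzoni [CS] proved local smoothing for small long-range perturbations of $\mathbb R^3$ and for some warped products. They raised the problem of Strichartz estimates.
- Ben-Artzi, Cacciafesta, de Suzzoni and Zhang [BCSZ] proved weighted Strichartz estimates by separation of variables.
- Cacciafesta, de Suzzoni and Meng [CSM] proved non-endpoint Strichartz estimates on $\mathbb R^3$ for small perturbations of size $O(|x|^{-1-\sigma})$.
- Herr and Hong [HH] proved endpoint estimates for half Klein–Gordon equations with small, time-dependent metric perturbations, and applied them to the cubic Dirac equation. Cho [Ch] treats that equation for another class of small time-dependent perturbations.

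For the flat metric with large potentials, Strichartz estimates are known when the thresholds are regular [EGG]. The effect of threshold eigenvalues on pointwise decay in flat space is studied in [EGT, GL].

This paper removes the smallness assumption for the space-times $-dt^2+g$ considered in [CS, CSM]. The answer differs from the scalar one.

### Setting

Let $(M,g)$ be a connected Riemannian manifold without boundary, of dimension $n\ge2$. Assume it is the union of a compact set and an end $\{x\in\mathbb R^n:|x|>R_0\}$, where $R_0\geq2$. Extend $|x|$ to a smooth function $r\ge1$ with $r\le R_0$ off the end. Write $a\in S^\mu$ if $|\partial^\alpha a|\le C_\alpha r^{\mu-|\alpha|}$ on the end for all $\alpha$.

Let $D$ be a symmetric first-order operator with smooth coefficients on a Hermitian bundle, whose principal symbol has square $|\xi|_g^2$. Assume that in an orthonormal frame over the end, for some $\rho\in(0,1)$,
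$$D=-iA^j\partial_j+B,\qquad A^j-A_0^j\in S^{-\rho},\qquad B\in S^{-1-\rho}.\tag{1.1}$$
Here $D_0=-iA_0^j\partial_j$ has constant coefficients and $D_0^2=-\Delta$. The main example is the spin Dirac operator of a metric with $g_{jk}-\delta_{jk}\in S^{-\rho}$. Magnetic potentials in $S^{-1-\rho}$ are also allowed. The operator $D$ is self-adjoint on $H^1$.

The Hamiltonian of mass $m\ge0$ is $H=D+m\beta$. If $m>0$, $\beta$ is a Hermitian involution anticommuting with $D$. Thus $H^2=D^2+m^2$. Let $\Pi$ be the orthogonal projection onto $\ker_{L^2}D$, and let $P_c=1-\Pi$.

The space of *zero modes* is
$$\mathcal N=\{\psi:\ D\psi=0,\ \psi\to0\text{ at infinity}\}.$$
By Lemma 2.1, a zero mode is either $O(r^{-n})$ or has size comparable to $r^{1-n}$. In the second case we call it **slow**.

We call $M$ *nontrapping* if $r\to\infty$ along every geodesic.

### Results

Call $(p,q,\vartheta)$ *admissible* if $2\le p,q<\infty$, $0\le\vartheta\le1$ (with $\vartheta=0$ when $m=0$), and
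$$\frac2p\le(n-1+\vartheta)\Big(\frac12-\frac1q\Big).$$
Set $\gamma=(n+\vartheta)(\frac12-\frac1q)-\frac1p$. These are the Euclidean wave and Klein–Gordon exponents.

**Theorem A.** *Let $M$ be nontrapping and let $(p,q,\vartheta)$ be admissible. Consider the estimate*
$$\|e^{-itH}P_cf\|_{L^p(\mathbb R;L^q(M))}\le C\,\big\||H|^\gamma f\big\|_{L^2}.\tag{S}$$

1. *If there is no slow zero mode, (S) holds.*
2. *If there is a slow zero mode, (S) holds if and only if*
$$q\le n\quad(\text{when }m=0),\qquad\qquad \frac4p\le n-2\quad(\text{when }m>0).\tag{1.2}$$

**Theorem B.** *Let $M$ be nontrapping. If $n=2$, assume there is no slow zero mode. Then for $s>1/2$,*
$$\big\|r^{-s}(|D|/|H|)^{1/2}e^{-itH}P_cf\big\|_{L^2(\mathbb R\times M)}\le C\|f\|_{L^2}.$$
*If $m>0$, $n\ge3$ and $s>1$, then*
$$\|r^{-s}e^{-itH}P_cf\|_{L^2(\mathbb R\times M)}\le C\|f\|_{L^2}\tag{1.3}$$
*holds if and only if $n\ge4$ or there is no slow zero mode.*

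**Theorem C.** *Let $D$ be the spin Dirac operator.*

1. *If $g$ has nonnegative scalar curvature, or if $M$ is diffeomorphic to $\mathbb R^2$, then $\mathcal N=0$.*
2. *There is a smooth nontrapping metric on $\mathbb R^3$, Euclidean outside a ball, with a slow zero mode.*

For the metric in part 2, the scalar estimates hold. But both classical estimates fail for the Dirac equation, even after the bound states are removed: the $L^4_{t,x}$ estimate for $m=0$ and the $L^{10/3}_{t,x}$ estimate for $m>0$.

**Corollary D.** *Let $n=3$, $m>0$, $M$ nontrapping and $\mathcal N=0$. Let $F$ be a fibrewise cubic form in $(u,\bar u)$ whose coefficients are bounded with all derivatives. For $s>1$ and small $f\in H^s$, the problem*
$$i\partial_tu=Hu+F(u),\qquad u(0)=f,$$
*has a unique global solution in $C_b(\mathbb R;H^s)\cap L^2_tL^\infty_x$. There are $f_\pm\in H^s$ with $\|u(t)-e^{-itH}f_\pm\|_{H^s}\to0$ as $t\to\pm\infty$.*

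Time-dependent metrics, which [HH, Ch] allow when they are small, are not treated here.

### Method and notation

Section 2 measures the effect of zero modes by a local Bernstein inequality.

Section 3 proves a spectral bound that is uniform over all nonzero energies. It uses a virial–Morawetz multiplier as in [CS]. Smallness of the metric is replaced by smallness of a spectral window, an idea of Mourre [Mo].

Section 4 converts local smoothing into Strichartz estimates. It uses Isozaki–Kitada phases [BT] and the localization idea of [ST]. The endpoint is reached by evolving in a space variable, a device I know from [IK].

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R=\chi(r/R)$ and $B_R=\{r\le R\}$. Let $\nu=1$ if there is a slow zero mode, and $\nu=0$ otherwise. Set
$$\omega(\lambda)=\sqrt{\lambda^2+m^2},\quad U(t)=e^{-it\omega(|D|)},\quad E_\lambda=1_{[\lambda/2,2\lambda]}(|D|),\quad T_\lambda=\frac1{\lambda\omega'(\lambda)}.$$
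On the two spectral subspaces $H\geq0$ and $H<0$ we have $e^{-itH}=U(\pm t)$. Hence each estimate above is equivalent to the same estimate for $U$.

In a chart, let $P=-\partial_jg^{jk}\partial_k$ act componentwise. Then
$$D^2=P+b^j\partial_j+c,\qquad\text{with }b^j\in S^{-1-\rho},\ c\in S^{-2-\rho}\text{ on the end.}\tag{1.4}$$
We use interior elliptic estimates and Aronszajn's unique continuation theorem freely.

## 2. Zero modes

**Lemma 2.1.** *Every $\psi\in\mathcal N$ belongs to $S^{1-n}$. Either $\psi=O(r^{-n})$, or $|\psi|\approx r^{1-n}$ for large $r$.*

*Proof.* Cut $\psi$ off to the end, obtaining $\tilde\psi$ on $\mathbb R^n$, and put $F=D_0\tilde\psi$. If $\psi=O(r^{-a})$ with $a\ge0$, scaled elliptic estimates give $\psi\in S^{-a}$. Then $F=O(r^{-a-1-\rho})$.

By Liouville's theorem $\tilde\psi=\Gamma*F$, where $\Gamma(x)=c_nA_0^jx_j|x|^{-n}$ is the fundamental solution. If $F=O(r^{-b})$, then
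$$\Gamma*F=\begin{cases}O(r^{1-b}),&1<b<n,\\ \Gamma(x)\int F+O(r^{1-b}+r^{-n}),&b>n,\ b\ne n+1.\end{cases}$$
Start from $a=0$ and iterate, decreasing $b$ slightly when it is an integer. This gives $\psi=\Gamma(x)\int F+o(r^{1-n})$. If $\int F\ne0$, then $|\psi|\approx r^{1-n}$. Otherwise the iteration continues to $\psi=O(r^{-n})$. ∎

In particular $\mathcal N=\ker_{L^2}D$, unless $n=2$ and $\nu=1$.

**Lemma 2.2.** *The space $\mathcal N$ is finite dimensional. Let $\pi v\in\mathcal N$ be the best approximation to $v$ in $L^2(B_{R_0})$, extended by continuity to locally integrable $v$. For $1<p<n$, $p^*=np/(n-p)$, and compactly supported $v\in W^{1,p}$,*
$$\|v-\pi v\|_{p^*}\lesssim\|Dv\|_p.$$

*Proof.* Let $Y=\{v\in L^{p^*}:\nabla v\in L^p\}$, using a connection that is trivial on the end. The Calderón–Zygmund and Sobolev inequalities give $\|v\|_Y\lesssim\|D_0v\|_p$ on $\mathbb R^n$. Far out, $A^j-A_0^j$ is small in $L^\infty$ and $B$ is small in $L^n$. Together with interior estimates, this gives, for some $R$,
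$$\|v\|_Y\lesssim\|Dv\|_p+\|v\|_{L^p(B_R)}.$$
By Rellich's theorem, $D:Y\to L^p$ has finite-dimensional kernel and is bounded below on any closed complement of it. The kernel is $\mathcal N$, by elliptic estimates and Lemma 2.1. By unique continuation $\pi$ is well defined, and $\ker\pi$ is such a complement. ∎

From here through Section 5.2, we exclude the case $n=2$, $\nu=1$. Thus $\mathcal N\subset L^2$.

**Lemma 2.3 (local Bernstein inequality).** *For $1<q<\infty$ and $L\ge R_0$, there are $K,L'$ such that for $0<\lambda\le1$ and $u=E_\lambda u$,*
$$\|u\|_{L^q(B_{L/\lambda})}\lesssim\big(\lambda^{\frac n2-\frac nq}+\nu\lambda^{\frac n2-1}\big)\mathcal M(u),\qquad \mathcal M(u)=\sum_{|k|\le K}\|(D/\lambda)^ku\|_{L^2(B_{L'/\lambda})}.$$

*Proof.* Call $q$ *good* if this holds for every $L$ without the term containing $\nu$. By Hölder's inequality, the good exponents form an interval containing $(1,2]$. The parameters $K,L'$ may increase at each of the finitely many steps below.

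Let $p<n$ be good and let $q=p^*$. Put $R=L/\lambda$, $v=\chi_Ru$ and $\psi=\pi v$. Apply Lemma 2.2, and use the goodness of $p$ for $u$ and $Du/\lambda$:
$$\|v-\psi\|_q\lesssim\|Dv\|_p\lesssim\lambda^{\frac n2-\frac nq}\mathcal M(u).\tag{2.1}$$
To estimate $\psi$, write
$$\|\psi\|_2^2\lesssim\langle\psi,\chi_R\psi\rangle=\langle D^{-1}u,D(\chi_R^2\psi)\rangle-\langle v-\psi,\chi_R\psi\rangle.$$
Since $|\psi|\lesssim r^{\nu-n}\|\psi\|_2$ and $D\psi=0$, we have $\|D(\chi_R^2\psi)\|_2\lesssim R^{\nu-1-n/2}\|\psi\|_2$. Therefore
$$\|\psi\|_2\lesssim\Big(\lambda^{\frac n2-\nu}+\lambda^{\frac n2-\frac nq}\|r^{\nu-n}\|_{L^{q'}(B_{2R})}\Big)\mathcal M(u).\tag{2.2}$$
Also $\|\psi\|_q\lesssim\|\psi\|_2$, because $q>n/(n-1)$.

If $\nu=0$, or if $\nu=1$ and $q<n$, the $L^{q'}$ norm in (2.2) is bounded, and $q$ is good. By iteration, every $q$ is good when $\nu=0$, and every $q<n$ is good when $\nu=1$.

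Finally let $\nu=1$, and take any $q>n$ in (2.2). The $L^{q'}$ norm is $O(R^{1-n/q})$, so $\|\psi\|_2\lesssim\lambda^{n/2-1}\mathcal M(u)$. The section $\psi$ does not depend on $q$. Combining this bound with (2.1) proves the lemma for all $q\ge n$. ∎

## 3. A spectral estimate at all energies

For a real vector field $X$ on the end, put $\mathcal A=X\cdot\nabla+\frac12\operatorname{div}X$. Integration by parts in Lebesgue measure gives
$$\operatorname{Re}\langle Pv,\mathcal Av\rangle=\operatorname{Re}\int g^{jk}(\partial_jX^l)\partial_kv\,\overline{\partial_lv}-\tfrac12(Xg^{jk})\partial_jv\,\overline{\partial_kv}+\tfrac12g^{jk}(\partial_j\operatorname{div}X)\partial_kv\,\bar v.\tag{3.1}$$

**Lemma 3.1.** *$D$ has no nonzero eigenvalue.*

*Proof.* We use the weighted commutator method of Froese and Herbst [FH]. Let $Du=\lambda u$ with $\lambda\ne0$ and $u\in L^2$.

Take $X^j=g^{jk}x_k$ and a radial weight $\varphi$. A dot denotes $r\partial_r$. Suppose that $k=\dot\varphi$ satisfies $k\ge0$ and $|\dot k|+|\ddot k|\lesssim k$. With $a=k/r^2$ and $V=|\nabla\varphi|_g^2$, set
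$$F:=e^\varphi(P-\lambda^2)e^{-\varphi}v=\big(P-\lambda^2-V+2a\mathcal A+(Xa)\big)v.$$
For $\mu=1-r^{-\rho/2}$ and $v$ compactly supported in the end,
$$\operatorname{Re}\langle F,\mathcal Av\rangle=\operatorname{Re}\langle Pv,\mathcal Av\rangle+\int2a|\mathcal Av|^2+\tfrac12(XV-X^2a)|v|^2,$$
$$\operatorname{Re}\langle F,\mu v\rangle=\int\mu\big(|\nabla v|_g^2-(\lambda^2+V)|v|^2\big)+(\tfrac12P\mu-aX\mu)|v|^2.$$
By (3.1),
$$\operatorname{Re}\langle Pv,\mathcal Av\rangle=\int|\nabla v|_g^2+O(r^{-\rho})(|\nabla v|^2+|v|^2).$$
Also $V+\frac12XV=k\dot k\,r^{-2}+O(k^2r^{-2-\rho})$ and $X^2a=O(kr^{-2})$. Hence, if $v$ is supported in $r\ge R$ with $R$ large,
$$\operatorname{Re}\langle F,(\mathcal A-\mu)v\rangle\ge\int\tfrac12r^{-\rho/2}|\nabla v|^2+\Big[\frac{\lambda^2}2+\frac{k\dot k-Ck^2r^{-\rho/2}-Ck}{r^2}\Big]|v|^2.\tag{3.2}$$

We use two families of weights, with $\tau\ge1$.

- (a) $\varphi=\tau\log\frac r{1+\epsilon r}$. Here $k\le\tau$, so the bracket is at least $\lambda^2/4$ for $R\ge R(\tau)$, uniformly in $\epsilon>0$.
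- (b) $k=\tau(1-r^{-\rho/4})$. Here $k\dot k\gtrsim\tau^2r^{-\rho/4}$, and $C\tau\le\delta\tau^2r^{-\rho/4}+C_\delta r^{\rho/4}$ for any $\delta>0$. So the bracket is $\gtrsim1+k^2r^{-2-\rho/4}$, with $R$ independent of $\tau$.

In both cases the right side of (3.2) is $\gtrsim\int r^{-\rho/2}\mathbf e$, where $\mathbf e=|\nabla v|^2+(1+k^2r^{-2})|v|^2$.

Take $v=e^\varphi(1-\chi_R)u$. This is allowed whenever $v\in H^1$, since an extra cutoff $\chi_{R'}$ produces errors $O(\|v\|^2_{H^1(r\geq R')})$. By (1.4),
$$|F|\le Cr^{-1-\rho}\mathbf e^{1/2}+C_{R,u}e^\varphi1_{R\le r\le2R},\qquad|(\mathcal A-\mu)v|\lesssim r\,\mathbf e^{1/2}.$$
For large $R$ the first term is absorbed, and
$$\int r^{-\rho/2}\mathbf e\le C_{R,u}e^{2\varphi(2R)}.$$
Use (a) and let $\epsilon\to0$. This shows that $r^\tau u\in H^1$ for every $\tau$. We may then use (b), and letting $\tau\to\infty$ gives $u=0$ for $r>2R$. Unique continuation gives $u=0$. ∎

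From now through Section 5, $M$ is nontrapping. For $\lambda\ne0$, put $\ell=\min(1,|\lambda|)$.

**Lemma 3.2.** *For every $\epsilon>0$ and $R\ge R_0$, there is $C$ such that for all real $\lambda\ne0$ and all $u\in H^1$,*
$$\|u\|_{L^2(B_{R/\ell})}\le\epsilon\|u\|_2+C\ell^{-1}\|(D-\lambda)u\|_2.$$

*Proof.* Otherwise there are $u_j,\lambda_j$ with
$$\|u_j\|_2=1,\qquad\|u_j\|_{L^2(B_{R/\ell_j})}\ge\epsilon,\qquad\|(D-\lambda_j)u_j\|_2=o(\ell_j).$$
After passing to a subsequence, there are three cases.

*Case 1: $\lambda_j\to\lambda\ne0$.* By Rellich's theorem, a weak limit of $u_j$ is a nonzero eigenfunction. This contradicts Lemma 3.1.

*Case 2: $\lambda_j\to0$.* The functions $\ell_j^{-n/2}u_j(y/\ell_j)$ are bounded in $H^1_{\rm loc}(\mathbb R^n\setminus0)$. Any limit $\tilde u$ lies in $L^2(\mathbb R^n)$ and solves $(D_0\mp1)\tilde u=0$ away from the origin. For $n\ge2$, no nonzero element of $H^{-1}$ is supported at a point. So the equation holds on all of $\mathbb R^n$, and the Fourier transform gives $\tilde u=0$. Thus
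$$\|u_j\|_{L^2(\delta\le\ell_jr\le R)}\to0\qquad\text{for every }\delta>0.\tag{3.3}$$

Every weak limit of $u_j$ lies in $\mathcal N$. For $\psi\in\mathcal N$,
$$\langle u_j,\psi\rangle=-\lambda_j^{-1}\langle(D-\lambda_j)u_j,\psi\rangle\to0.$$
Hence $u_j\rightharpoonup0$. For $v_j=\chi_{R/\ell_j}u_j$, it follows that $\|\pi v_j\|_2\to0$.

Fix $p\in(\frac{2n}{n+2},2)$, and let $a=\frac n2-\frac n{p^*}>0$. Since $\|Dv_j\|_2\lesssim\ell_j$, Lemma 2.2 and Hölder's inequality give $\|v_j-\pi v_j\|_{p^*}\lesssim\ell_j^a$. Applying Hölder's inequality again,
$$\limsup_j\|u_j\|_{L^2(B_{\delta/\ell_j})}\lesssim\delta^a.$$
For small $\delta$, this and (3.3) give a contradiction.

*Case 3: $|\lambda_j|\to\infty$.* We use defect measures, as in [Bu]; see [Zw, Chapter 5]. Project $u_j$ onto a spectral interval about $\lambda_j$ whose length tends to zero slowly. This changes $u_j$ by $o(1)$. With $h=|\lambda_j|^{-1}$, we then have $(h^2D^2-1)u_j=o(h)$.

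Testing against scalar symbols $a$ gives a semiclassical measure $\mu$, of mass at most one, on the unit cosphere bundle. By (1.4),
$$\tfrac ih[h^2D^2,\operatorname{Op}_h(a)]=\operatorname{Op}_h(\{|\xi|_g^2,a\})+O(h).$$
Since $D$ is self-adjoint, $\mu$ is invariant under the geodesic flow $G_t$. For compact $Z$, nontrapping and dominated convergence give
$$\mu(Z)=\int1_Z\circ G_t\,d\mu\longrightarrow0.$$
So $\mu=0$. As $h\nabla u_j$ is bounded in $L^2$, it follows that $u_j\to0$ in $L^2_{\rm loc}$, a contradiction. ∎

**Proposition 3.3.** *For $s>1/2$, uniformly in $\lambda\ne0$ and $\eta>0$,*
$$\big\|\langle\ell r\rangle^{-s}1_{[\lambda-\eta,\lambda+\eta]}(D)\big\|_{2\to2}^2\lesssim\eta/\ell.$$

*Proof.* We may assume $\eta\le\ell$ and $2s\le1+\rho/2$. Replace $g,D,x,r$ by $\ell^2g,D/\ell,\ell x,\ell r$. The bounds (1.1) hold uniformly where the new $r$ exceeds $R_0$, and Lemma 3.2 takes its form for $\ell=1$. So we may assume $\ell=1$ and $|\lambda|\ge1$.

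Let $u$ be a unit vector in the range of the projection. On $r\ge2R_0$, put $\mathbf e=|\nabla u|^2+\lambda^2|u|^2$. Elliptic estimates for $D$ on unit balls give, uniformly in $R\le\infty$,
$$\int_{2R_0\le r\le R}\mathbf e\lesssim\lambda^2\|u\|^2_{L^2(B_{2R})}+\eta^2.\tag{3.4}$$
The function $v=(1-\chi_{2R_0})u$ satisfies
$$(P-\lambda^2)v=G+Z,\qquad\|G\|_2\lesssim|\lambda|\eta,\qquad|Z|\lesssim r^{-1-\rho}\mathbf e^{1/2}1_{r\ge2R_0}.$$

For $L\ge1$, let $w=\langle r/L\rangle^{-s}$ and $X=\frac xr\int_0^rw^2$. Since $w$ decreases, $(\partial_jX^l)\ge w^2I$. Uniformly in $L$,
$$|X|\lesssim L,\qquad r^{-\rho}\big(r^{-1}|X|+|\partial X|\big)\lesssim r^{-\rho/2}w^2,\qquad|\partial^2X|+|\partial (w^2)|\lesssim L^{-1}w^2.$$
In particular $\|\mathcal Av\|_2\lesssim L|\lambda|$.

Pair the equation with $\mathcal Av$ and use (3.1) to bound $\int w^2|\nabla v|^2$. Then pair it with $w^2v$ to bound $\lambda^2\int w^2|v|^2$. The result is
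$$\int_{r\ge2R_0}w^2\mathbf e\lesssim L\lambda^2\eta+\int_{r\ge2R_0}(L^{-1}+r^{-\rho/2})w^2\mathbf e.$$
The contribution of $2R_0\le r\le4R_0$, where $v\neq u$, is included in the last term.

Fix $R$ large. For $L\ge R$, the part of the last integral over $r\ge R$ is absorbed. By (3.4),
$$\|wu\|_2^2\le C_0\big(L\eta+\|wu\|^2_{L^2(B_{2R})}\big),$$
where $C_0$ and $R$ do not depend on $L$. Lemma 3.2, applied to $wu$, gives
$$\|wu\|_{L^2(B_{2R})}\le\epsilon\|wu\|_2+C_\epsilon\big(\eta+L^{-1}\|wu\|_2\big).$$
Choose $\epsilon$ small, and then $L$ large. We obtain $\|wu\|_2^2\lesssim\eta$. ∎

Kato's criterion [Ka] applies to a bounded operator $W$ and a self-adjoint operator $A$. If $\|W1_I(A)\|^2\le C|I|$ for all intervals $I$, then $\int\|We^{-itA}f\|^2dt\le2\pi C\|f\|^2$. Taking $A=\omega(|D|)$ on the range of $E_\lambda$, we get
$$\|\langle\ell r\rangle^{-s}U(t)E_\lambda f\|_{L^2L^2}\lesssim(\Lambda T_\lambda)^{1/2}\|f\|_2,\qquad\Lambda=\max(1,\lambda).\tag{3.5}$$

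## 4. A Strichartz estimate at unit frequency

This section takes place on $\mathbb R^n$. Fix an admissible triple and $s>1/2$. For $\Lambda\ge1$, put $w=\Lambda^{-1/2}\langle x/\Lambda\rangle^{-s}$.

Let $\varpi$ be a real function on $[1/4,4]$ with
$$\varpi'\approx1,\qquad\varpi''\approx\zeta\in[0,1],\qquad|\varpi^{(k)}|\le C_k\quad(k\ge1).\tag{4.1}$$
Put $\kappa=\zeta^{-\frac\vartheta2(\frac12-\frac1q)}$, with $\kappa=1$ if $\vartheta=0$.

We consider functions of the form $v(t)=\int_{1/3}^3e^{-it\varpi(\sigma)}v_\sigma\,d\sigma$, and regard $\sigma$ as a Fourier multiplier in time. By Plancherel's theorem, the $L^2_t$ and $L^2_\sigma$ norms are comparable. By the Bernstein and Sobolev inequalities, $\|v\|_{L^pL^q}\lesssim\|v\|_{L^2H^n}$.

For $e\in\{\pm e_1,\dots,\pm e_n\}$, let $\mathcal C_e=\{\theta\in\mathbb S^{n-1}:\theta\cdot e>1/(2\sqrt n)\}$. These caps cover the sphere.

Let $g^{jk}$ be smooth, real and symmetric on an open set $\mathcal O$, with $|g^{jk}-\delta^{jk}|\le\epsilon$. Suppose that for each $e$ and each half-space $\mathcal H=\{\pm x\cdot e\ge0\}$, there is a smooth real function $S(x,\theta)$ on $\mathcal H\times\mathcal C_e$ with
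$$\|\nabla_xS(x,\theta)-\theta\|_{C^N_\theta}\le\epsilon\qquad(x\in\mathcal H),\tag{4.2}$$
$$g^{jk}\partial_jS\,\partial_kS=1,\qquad\|\partial_j(g^{jk}\partial_kS)\|_{C^N_\theta}\le C_*w^2\qquad(x\in\mathcal H\cap\mathcal O).\tag{4.3}$$

**Proposition 4.1.** *There are $N$ and $\epsilon>0$, independent of $\Lambda,\zeta,C_*$, with the following property. Let $v,F,G$ have the above form and be supported in $\mathcal O$. Suppose $v\in L^2H^{n+2}$ and $(P-\sigma^2)v=F+G$. Then for every $T\ge1$,*
$$\|v\|_{L^pL^q}\lesssim\kappa\mathcal R,$$
*where*
$$\mathcal R=\|wv\|_{L^2L^2}+\sum_{|\alpha|\le n}\|w^{-1}\partial^\alpha F\|_{L^2L^2}+T^{-1/2}\|v\|_{L^2H^1}+T^{1/2}\|G\|_{L^2H^n}.$$
*The implied constant is independent of $\Lambda,\zeta,T$.*

*Proof.* Let $b_e$ be a smooth partition of unity subordinate to the caps. Let $\phi\in C_c^\infty(1/4,4)$ equal $1$ on $[1/3,3]$. In Steps 1 and 2, take $e=e_1$ and $\mathcal H=\{x_1\ge0\}$; the other cases are identical. Write $x=(x_1,x')$.

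Since $\mathcal H$ is convex, (4.2) gives
$$S(x,\theta)-S(y,\theta)=(x-y)\cdot\Theta(x,y,\theta),\qquad\|\Theta-\theta\|_{C^N_\theta}\le\epsilon.$$
If $x_1=y_1$, the $\theta$-gradient of this phase has size $\gtrsim|x-y|$ on $\mathcal C_e$. So for amplitudes $c$ supported in a fixed compact subset of the cap,
$$\Big|\int e^{i\sigma(x-y)\cdot\Theta}c\,d\theta\Big|\lesssim\langle x'-y'\rangle^{-k}\|c\|_{C^k},\qquad k<N.\tag{4.4}$$
By $TT^*$ and Schur's test, if $c(x,\theta)$ is bounded in $C^N_\theta$, then the map
$$f\longmapsto\int e^{-i\sigma S(x,\theta)}c(x,\theta)f(x')\,dx'\tag{4.5}$$
is bounded from $L^2(\mathbb R^{n-1})$ to $L^2(\operatorname{supp}b_e)$, uniformly in $x_1$ and $\sigma$.

**Step 1: distorted plane waves.** Define
$$\mathcal E(t)a(x)=1_{\mathcal H}(x)\iint e^{i\sigma S(x,\theta)-it\varpi(\sigma)}\phi(\sigma)b_e(\theta)a(\sigma,\theta)\,d\sigma\,d\theta.$$
We claim that
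$$\|\mathcal E(t)a\|_{L^pL^q}\lesssim\kappa\|a\|_2.\tag{4.6}$$
The kernel of $\mathcal E(t+t')\mathcal E(t')^*$ on $\mathcal H\times\mathcal H$ is
$$K(t,x,y)=\iint e^{i\sigma(x-y)\cdot\Theta-it\varpi(\sigma)}\phi^2b_e^2\,d\sigma\,d\theta.$$

Write $x-y=dz$ with $|z|=1$. Extend $\Theta-\theta$ from $\operatorname{supp}b_e$ to the sphere by a cutoff. Then $z\cdot\Theta$ is a $C^N$-small perturbation of $z\cdot\theta$. It has exactly two critical points, both uniformly nondegenerate, with critical values $c_\pm=\pm1+O(\epsilon)$. Stationary phase gives
$$K=\sum_\pm\int e^{i\sigma dc_\pm-it\varpi(\sigma)}a_\pm(\sigma;x,y)\,d\sigma.$$
The amplitudes are supported in $\operatorname{supp}\phi$. They and their first $n+1$ derivatives in $\sigma$ are $O(\langle d\rangle^{-(n-1)/2})$.

At $t=0$, integration by parts gives $K=O(\langle d\rangle^{-n-1})$. Hence $\mathcal E(t)$ is uniformly bounded into $L^2$.

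If $d\le c|t|$ with $c$ small, integration by parts gives $K=O(\langle t\rangle^{-n-1})$. If $d\ge c|t|$, we apply van der Corput's lemma. In both cases,
$$|K|\lesssim\langle t\rangle^{-\frac{n-1}2}\langle\zeta t\rangle^{-\frac12}\lesssim\zeta^{-\frac\vartheta2}\langle t\rangle^{-\frac{n-1+\vartheta}2}.$$

By Keel and Tao [KT, Theorem 1.2], an $L^2$ bound and a kernel bound $\langle t\rangle^{-a}$ imply the $L^pL^q$ estimate for finite $p,q\geq2$ with $\frac1p\le a(\frac12-\frac1q)$. Multiplying the spatial measure by a constant shows that an extra factor $A$ in the kernel bound costs $A^{1/2-1/q}$. This proves (4.6).

**Step 2: flux through hyperplanes.** Define
$$W(x_1,\sigma,\theta)=\int e^{-i\sigma S}g^{1k}(-i\partial_k+\sigma\partial_kS)v_\sigma\,dx'.$$
The eikonal equation gives the identity
$$-i\partial_j\big[e^{-i\sigma S}g^{jk}(-i\partial_k+\sigma\partial_kS)v_\sigma\big]=e^{-i\sigma S}\big[F_\sigma+G_\sigma-i\sigma\,\partial_j(g^{jk}\partial_kS)\,v_\sigma\big].$$
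So $-i\partial_1W$ is the $x'$-integral of the right side. These integrals are understood through (4.5), and the identity is justified by a cutoff in $x'$.

Let $\|\cdot\|$ denote the $L^2_{\sigma,\theta}$ norm over $\theta\in\operatorname{supp}b_e$. By (4.5), at each $x_1$,
$$\|W\|\lesssim\|(v,\nabla v)\|_{L^2_{t,x'}},\qquad\|\partial_1W\|\lesssim\|(F,G,w^2v)\|_{L^2_{t,x'}}.$$
Put
$$Q_ev(t,x)=\frac1{2(2\pi)^{n-1}}\Big(\mathcal E(t)\big[\sigma^{n-2}W(x_1)\big]\Big)(x).$$
On $I_j=[jT,(j+1)T]$, write $W(x_1)=W(y_1)+\int_{y_1}^{x_1}\partial_1W$. Choose $y_1\in I_j$ so that $\|W(y_1)\|^2$ is at most its mean over $I_j$. Minkowski's inequality and (4.6) give
$$\|Q_ev\|_{L^pL^q(x_1\in I_j)}\lesssim\kappa\Big[\Big(\frac1T\int_{I_j}\|W\|^2\Big)^{1/2}+\int_{I_j}\|\partial_1W\|\Big].$$
Since $p,q\ge2$, we may sum these bounds in $\ell^2_j$. For $G$, use Cauchy–Schwarz on each $I_j$. For $F$ and $w^2v$, use Cauchy–Schwarz and $\int\sup_{x'}w^2\,dx_1\lesssim1$. Define $Q_ev$ on the opposite half-space using its own phase. We obtain
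$$\|Q_ev\|_{L^pL^q}\lesssim\kappa\mathcal R.\tag{4.7}$$

**Step 3: recovering $v$.** Let $Q_e^0$ be the same operator with $g^{jk}=\delta^{jk}$ and $S=x\cdot\theta$. It is a Fourier multiplier. For $e=e_1$, the substitution $\xi'=\sigma\theta'$ shows that its symbol is
$$q_e(\sigma,\xi)=\tfrac12\phi(\sigma)b_e(\theta)\Big(1+\frac{\xi_1}{\sigma\theta_1}\Big),\qquad\theta=\Big(\sqrt{1-|\xi'|^2/\sigma^2},\ \xi'/\sigma\Big),$$
extended smoothly by zero. On $|\xi|=\sigma$, it equals $\phi(\sigma)b_e(\xi/\sigma)$. Consequently
$$\phi(\sigma)=\chi(|\xi|/4)\sum_eq_e+\mu(\sigma,\xi)(|\xi|^2-\sigma^2).$$
Here $\mu$ is smooth, compactly supported in $\sigma$, and a symbol of order $-2$ in $\xi$. By Mikhlin's theorem and two integrations by parts in $\sigma$, its time-convolution kernel is $O(\langle t\rangle^{-2})$ as an operator $W^{-1,q}\to W^{1,q}$. Since
$$(-\Delta-\sigma^2)v=F+G+\partial_j\big((g^{jk}-\delta^{jk})\partial_kv\big),$$
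we obtain
$$\|v\|_{L^pW^{1,q}}\lesssim\sum_e\|Q_e^0v\|_{L^pL^q}+\mathcal R+\epsilon\|v\|_{L^pW^{1,q}}.\tag{4.8}$$

For fixed $\sigma$ and $x_1$, the difference $Q_e-Q_e^0$ acts on $(v_\sigma,\nabla v_\sigma)$ by an integral kernel in $(x',y')$. The amplitudes of the two operators differ by $O(\epsilon)$ in $C^N_\theta$. Their exponentials differ by
$$\int_0^1i\sigma(x-y)\cdot(\Theta-\theta)\,e^{i\sigma(x-y)\cdot(\theta+\tau(\Theta-\theta))}\,d\tau.$$
Estimate (4.4) applies to each intermediate phase. So this kernel and its first two $\sigma$-derivatives are $O(\epsilon\langle x'-y'\rangle^{-n})$. The space-time kernel is therefore $O(\epsilon\langle t-t'\rangle^{-2}\langle x'-y'\rangle^{-n})$, and
$$\|(Q_e-Q_e^0)v\|_{L^pL^q}\lesssim\epsilon\|v\|_{L^pW^{1,q}}.$$
The norm on the right is finite. Combine this with (4.7) and (4.8), and take $\epsilon$ small. ∎

## 5. Proofs of Theorems A and B

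### 5.1 The dyadic estimate

**Proposition 5.1.** *Let $\kappa$ be defined with $\zeta=m^2/\omega(\lambda)^2$. For all $\lambda>0$,*
$$\|U(t)E_\lambda f\|_{L^pL^q}\lesssim T_\lambda^{1/p}\big(\kappa\lambda^{\frac n2-\frac nq}+\nu1_{\lambda\le1}\lambda^{\frac n2-1}\big)\|f\|_2.$$

*Proof.* Fix $s$ with $1<2s\le1+\rho$. Multiply lengths by $\lambda$ and measure time in units of $T_\lambda$. Put $\mathcal D=D/\lambda$ and $\varpi(\sigma)=T_\lambda\omega(\lambda\sigma)$. This function satisfies (4.1) uniformly.

The rescaled solution is $u=e^{-it\varpi(|\mathcal D|)}u(0)$, which we normalize in $L^2$. Estimate (3.5) gives, for each $k$,
$$\|\Lambda^{-1/2}\langle\ell r\rangle^{-s}\mathcal D^ku\|_{L^2L^2}+\|\mathcal D^ku\|_{L^\infty L^2}\lesssim1.\tag{5.1}$$
Here $r$ is the original radius. We apply Proposition 4.1 in coordinates $y=\lambda x$, in two kinds of region.

*The end, for every $\lambda$.* We use [BT, Proposition 3.1], applied to any extension of the metric from the far end to $\mathbb R^n$. For each $c<1$, it provides smooth real phases $S_\pm(x,\theta)$ such that:

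- $S_\pm-x\cdot\theta\in S^{1-\rho}$, uniformly with all $\theta$-derivatives;
- $|\nabla S_\pm|_g=1$ when $|x|$ is large and $\pm x\cdot\theta>-c|x|$.

For $c$ close to $1$, the angular condition holds whenever $\pm x\cdot e\ge0$, $x\neq0$ and $\theta\in\mathcal C_e$. Take $\mathcal O=\{|y|>2R\Lambda\}$ and
$$S=y\cdot\theta+\big(1-\chi(|y|/(R\Lambda))\big)\big(\lambda S_\pm(y/\lambda,\theta)-y\cdot\theta\big).$$
Since $\lambda\le\Lambda$,
$$\|\partial_y^\alpha(S-y\cdot\theta)\|_{C^N_\theta}\lesssim|y|^{1-|\alpha|}(|y|/\Lambda)^{-\rho}1_{|y|\ge R\Lambda}.$$
Thus (4.2) and (4.3) hold with $\epsilon=O(R^{-\rho})$. Fix $R$ large, and put $\tilde\chi=1-\chi(|y|/(3R\Lambda))$.

*A small ball, for $\lambda\ge1$.* Take a chart centred at a given point, with $g^{jk}(0)=\delta^{jk}$. Near $0$, solve the noncharacteristic problem
$$|\nabla S_0|_g=1,\qquad S_0=x\cdot\theta\ \text{ on }x\cdot e=0,\qquad\nabla S_0(0,\theta)=\theta.$$
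Take $\mathcal O=\{|y|<3\delta\lambda\}$ and
$$S=y\cdot\theta+\chi(|y|/(3\delta\lambda))\big(\lambda S_0(y/\lambda,\theta)-y\cdot\theta\big).$$
Then (4.2) and (4.3) hold with $\epsilon=O(\delta)$. Fix $\delta$ small, and put $\tilde\chi=\chi(|y|/(\delta\lambda))$.

*Estimate in these regions.* In both regions, the weight in (5.1) is comparable to $w$. By (1.4), $P\tilde\chi-\tilde\chi\mathcal D^2$ is a first-order operator whose coefficients, with all their derivatives, are $O(w^2)$. By local elliptic estimates, (5.1) also controls all coordinate derivatives of $u$ on $\operatorname{supp}\tilde\chi$.

Choose a Schwartz function $\varphi$ with $\varphi(0)=1$ and compactly supported Fourier transform. Put $\varphi_T(t)=\varphi(t/T)$ and $v=\varphi_T\tilde\chi u$. For large $T$, $v$ has the form required in Section 4.

We have $\sigma^2=\Phi(i\partial_t)$, where $\Phi(\tau)=(\tau^2/T_\lambda^2-m^2)/\lambda^2$. Both $\Phi'$ and $\Phi''$ are uniformly bounded on the range of $\varpi$. Thus $(P-\sigma^2)v=F+G$, with
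$$F=\varphi_T(P\tilde\chi-\tilde\chi\mathcal D^2)u,\qquad G=-\tilde\chi\big(i\varphi_T'\,\Phi'(i\partial_t)-\tfrac12\varphi_T''\,\Phi''\big)u.$$
Here $\|v\|_{L^2H^1}\lesssim T^{1/2}$ and $\|G\|_{L^2H^n}\lesssim T^{-1/2}$. The two weighted terms in $\mathcal R$ are bounded by (5.1). So $\mathcal R\lesssim1$, uniformly in $T$. Letting $T\to\infty$ gives $\|\tilde\chi u\|_{L^pL^q}\lesssim\kappa$. Undoing the scaling multiplies this by $T_\lambda^{1/p}\lambda^{n/2-n/q}$.

*Conclusion.* For $\lambda\ge1$, the end and finitely many small balls cover $M$. For $\lambda\le1$, the remaining region is $B_{6R/\lambda}$, and there we apply Lemma 2.3. The function $\mathcal M(U(t)E_\lambda f)$ is $O(\|f\|_2)$ in $L^\infty_t$. By (3.5), it is $O(T_\lambda^{1/2}\|f\|_2)$ in $L^2_t$. Hence its $L^p_t$ norm is $O(T_\lambda^{1/p}\|f\|_2)$. ∎

### 5.2 The positive statements

*Theorem A.* The constant in Proposition 5.1 is comparable to
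$$\begin{cases}\lambda^\gamma,&\lambda\ge1,\\ \lambda^\gamma(1+\nu\lambda^{n/q-1}),&\lambda\le1,\ m=0,\\ \lambda^{n/2-n/q-2/p}+\nu\lambda^{n/2-1-2/p},&\lambda\le1,\ m>0.\end{cases}$$
It is $O(\omega(\lambda)^\gamma)$ if $\nu=0$ or if (1.2) holds.

We sum by a Littlewood–Paley decomposition in time, so no $L^q$ multiplier theorem for $D$ is needed. Write $P_cf=\sum_jf_j$, using a dyadic partition of unity in $\omega(|D|)-m$ with supports in $[2^{j-1},2^{j+1}]$. By convexity of $\omega$, we have $f_j=E_{\lambda_j}f_j$, where $\omega(\lambda_j)-m=2^j$.

The functions $u_j=e^{imt}U(t)f_j$ have time frequencies of size $2^j$. The Littlewood–Paley inequality for $L^q$-valued functions [Bo] and Minkowski's inequality give
$$\Big\|\sum u_j\Big\|_{L^pL^q}\lesssim\Big\|\Big(\sum|u_j|^2\Big)^{1/2}\Big\|_{L^pL^q}\le\Big(\sum\|u_j\|^2_{L^pL^q}\Big)^{1/2}\lesssim\||H|^\gamma f\|_2.$$
Apply this to finite sums and pass to the limit.

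*Theorem B.* By Plancherel's theorem in time, it suffices to treat each dyadic piece. For $\lambda\ge1$, use (3.5).

For $\lambda\le1$, choose $0<a<\min(s,n/2)$, and define $q$ by $\frac n2-\frac nq=a$. Hölder's inequality gives
$$\|r^{-s}u\|_2\lesssim\|u\|_{L^q(B_{R_0/\lambda})}+\lambda^s\|\langle\lambda r\rangle^{-s}u\|_2.$$
By Lemma 2.3 and (3.5),
$$\|r^{-s}U(t)E_\lambda f\|_{L^2L^2}\lesssim(\lambda^a+\nu\lambda^{n/2-1})T_\lambda^{1/2}\|f\|_2.$$
Taking $a=1/2$ proves the first estimate, since $\lambda T_\lambda=\omega(\lambda)/\lambda$. Taking $a=1$ proves (1.3) when $\nu=0$ or $n\ge4$.

### 5.3 Sharpness

Now allow any $n\ge2$, and let $\psi$ be a slow zero mode. Suppose that (S) holds and (1.2) fails.

On the range of $E_\lambda$, the spectrum of $\omega(|D|)$ lies in an interval of length $O(T_\lambda^{-1})$. Hence $E_\lambda=\int k_\lambda(t)U(t)E_\lambda\,dt$ for a function with $\|k_\lambda\|_{p'}\lesssim T_\lambda^{-1/p}$. So (S) implies, for each compact $Z\subset M$ and $\lambda\le1$,
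$$\|1_ZE_\lambda\|_{2\to2}\lesssim\lambda^a,\qquad\text{with }a>\tfrac n2-1.\tag{5.2}$$
Here $a=\frac n2-\frac nq$ if $m=0$, and $a=\frac2p$ if $m>0$. For $\lambda\ge1$, (5.2) is trivial. When $n=3$, estimate (1.3) likewise implies (5.2) with $a=1$. It remains to show that (5.2) is impossible.

Put $\psi_R=P_c(\chi_R\psi)$. By Lemma 2.1, for every $k\ge0$ and large $R$,
$$\|D^k\psi_R\|_2\lesssim R^{1-n/2-k}\sqrt{\log R}.$$
For $k=0$ and $n\ge3$, this uses $\psi_R=-P_c((1-\chi_R)\psi)$.

If $n\ge3$, choose $f_0\in C_c^\infty$ with $\Pi f_0=\psi$. For large $R$,
$$\langle f_0,\psi_R\rangle=\int(1-\chi_R)|\psi|^2\approx R^{2-n}.$$
If $n=2$, then $\psi\notin L^2$. So we can choose $f_0\in C_c^\infty$ with $\Pi f_0=0$ and $\langle f_0,\psi\rangle=1$. Again $\langle f_0,\psi_R\rangle\approx R^{2-n}$.

Take $k>a$. The adjoint of (5.2) gives
$$R^{2-n}\lesssim\sum_{\lambda\in2^{\mathbb Z}}\|E_\lambda f_0\|_2\|E_\lambda\psi_R\|_2\lesssim R^{1-\frac n2}\sqrt{\log R}\sum_{\lambda\in2^{\mathbb Z}}\lambda^a\min\big(1,(\lambda R)^{-k}\big).$$
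The right side is $O(R^{1-n/2-a}\sqrt{\log R})$. Since $a>n/2-1$, this is a contradiction as $R\to\infty$. Theorems A and B are proved. ∎

## 6. Proof of Theorem C

**Part 1.** Let $\psi\in\mathcal N$. By Lemma 2.1, we may integrate the Lichnerowicz formula with no boundary term:
$$\int|\nabla\psi|^2+\tfrac14\operatorname{Scal}|\psi|^2=0.$$
If $\operatorname{Scal}\ge0$, then $\psi$ is parallel and tends to zero, so $\psi=0$.

Now let $M$ be diffeomorphic to $\mathbb R^2$. Up to conjugation, each chiral component of $\psi$ is a holomorphic section of a square root of the canonical bundle [Hi]. Its square is a holomorphic one-form of size $O(r^{-2})$. This form equals $df$ for a holomorphic function $f$ that has a limit at infinity. By the maximum principle $f$ is constant, so $\psi=0$.

**Part 2.** The construction has three steps.

*A harmonic spinor on a sphere with a flat region.* Let $g_\tau$ be the Berger metric on $\mathbb S^3$, with Hopf fibres scaled by $\tau$. For a suitable orientation, its Dirac eigenvalues are
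$$\frac\tau2+\frac j\tau,\qquad\frac\tau2\pm\frac1\tau\sqrt{4jk\tau^2+(j-k)^2},\qquad j,k\ge1;$$
see [Hi] and [Bä, Theorem 3.1]. For $3.8\le\tau\le4.2$, the only eigenvalue in $[-\frac12,\frac12]$ is $\frac\tau2-2$, and it changes sign.

Take normal coordinates $z$ at a fixed point, depending smoothly on $\tau$, and set
$$\tilde g_\tau=g_\tau+\chi(|z|/\delta)(dz^2-g_\tau).$$
This metric is flat near the point. It is $O(\delta)$-close to $g_\tau$ in $C^1$, uniformly in $\tau$.

Dirac eigenvalues depend continuously on the metric in the $C^1$ topology [Bä]. So for small $\delta$, an eigenvalue still crosses zero, and some $\tilde g=\tilde g_\tau$ has a harmonic spinor $\phi\ne0$. By unique continuation, $\phi(o)\ne0$ at some point $o$ of the open flat region.

*Sending $o$ to infinity.* Let $z$ now be Euclidean coordinates centred at $o$. By the disc theorem, there is a diffeomorphism $\mathbb S^3\setminus\{o\}\to\mathbb R^3$ equal to $x=z/|z|^2$ near $o$. Choose a smooth $\Omega>0$ on $\mathbb S^3\setminus\{o\}$ equal to $|z|^{-2}$ near $o$.

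Then $g_1=\Omega^2\tilde g$ is a metric on $\mathbb R^3$ that is Euclidean outside a ball. By conformal covariance of the Dirac operator, $\Omega^{-1}\phi$ is harmonic for $g_1$. Its size is comparable to $|x|^{-2}$, so it is a slow zero mode.

*Removing trapping.* Let $\varrho=|x|^2$ and $g=e^{2F(\varrho)}g_1$. On $\ker d\varrho$,
$$\operatorname{Hess}_g\varrho=\operatorname{Hess}_{g_1}\varrho+F'(\varrho)|d\varrho|^2_{g_1}\,g_1.$$
The first term is positive definite near the origin and outside a ball. Choose $F'\ge0$ compactly supported, and large on the annulus between these regions. Then $\operatorname{Hess}_g\varrho$ is positive definite on $\ker d\varrho$ everywhere.

Along any geodesic, every critical point of $\varrho$ is now a strict local minimum. So $\varrho$ is eventually monotone. If it stayed bounded, a limit of time translates would be a geodesic on which $\varrho$ is constant. This is impossible, so $g$ is nontrapping.

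Finally, $F$ is constant near infinity. After a dilation of coordinates, $g$ is Euclidean outside a ball. The spinor $e^{-F}\Omega^{-1}\phi$ is a slow zero mode for $g$. ∎

## 7. Proof of Corollary D

Take $p=2$ and $q=2+4/\vartheta$, with $\vartheta>0$ small. Then
$$\gamma+\frac3q=1+\frac\vartheta{2+\vartheta}<s.$$
For $\lambda\ge1$, elliptic estimates and Sobolev embedding on balls of radius comparable to $1/\lambda$ give
$$\|v\|_\infty\lesssim\lambda^{3/q}\big(\|v\|_q+\lambda^{-1}\|Dv\|_q\big).$$
Apply this and Theorem A to the part of $f$ with $|D|\le1$, and to each higher dyadic piece. Summing gives
$$\|e^{-itH}f\|_{L^2L^\infty}\lesssim\|f\|_{H^s}.$$

The rest follows the flat argument of [MNO]. Let $\mathcal X=C_bH^s\cap L^2L^\infty$. By Minkowski's inequality, the Duhamel operator maps $L^1H^s$ to $\mathcal X$. The product estimate in $H^s\cap L^\infty$ gives
$$\|F(u)-F(v)\|_{L^1H^s}\lesssim(\|u\|_{\mathcal X}+\|v\|_{\mathcal X})^2\|u-v\|_{\mathcal X}.$$
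The contraction principle yields a global solution for small data. Uniqueness in $\mathcal X$ follows from the $L^2$ estimate for differences and Gronwall's inequality. Since $F(u)\in L^1H^s$, the function $e^{itH}u(t)$ converges in $H^s$ as $t\to\pm\infty$. ∎
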